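\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gkdim}{GKdim}
\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\her}{her}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Polynomial growth and $\Z$--stability]
{Polynomial growth of $C^*$--algebras, topological dimension of compact quantum groups and $\Z$--stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D'Andrea, Pinzari and Rossi have proposed the Gelfand-Kirillov dimension as a topological dimension for compact quantum groups. We show that its finiteness forces regularity properties expected of a finite dimensional non-commutative space, and that no coproduct is needed for this. Every separable, simple, non-elementary $C^*$--algebra with a dense $^*$--subalgebra of finite Gelfand-Kirillov dimension absorbs the Jiang-Su algebra, and hence has nuclear dimension at most one. Without simplicity, finite dimension implies $m$--comparison, and it implies pureness in the absence of elementary subquotients. The results apply to all subquotients of $C(G)$, for $G$ a compact quantum group of finite topological dimension, of Kac type or not.
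\end{abstract}

\maketitle

\section{Introduction}

Growth of discrete quantum groups was studied by Banica and Vergnioux \cite{BV}, who found that the dual of a simply connected compact Lie group grows polynomially, with exponent the dimension of the group. D'Andrea, Pinzari and Rossi \cite{DPR} identified the exponent with the Gelfand-Kirillov dimension of the dense Hopf algebra $\Q_G$, proved that it is the covering dimension for every compact group $G$, and adopted it as the topological dimension of a compact quantum group. They also proved $^*$--regularity of the Fourier algebra under polynomial growth, in the Kac case, and read this as a geometric consequence of finite dimensionality.

Their proposal raises a basic question. The GK dimension is computed by counting linearly independent words in a dense subalgebra. Does it control the topology of the non-commutative space, that is, the structure of the $C^*$--algebra? On a space of finite dimension, a vector bundle embeds into any bundle of sufficiently larger rank. The non-commutative forms of this principle are the comparison properties of the Cuntz semigroup. For simple nuclear algebras, the decisive property is tensorial absorption of the Jiang-Su algebra $\Z$. In the separable, non-elementary case it is equivalent to finite nuclear dimension \cite{Winter, Tikuisis, CETWW, CE}, and it is the regularity hypothesis of the classification theorem, see \cite{CGSTW}. Both comparison and $\Z$--stability can fail for simple algebras built from spaces of unbounded dimension \cite{Toms}.

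The aim of this paper is to derive these properties from growth alone. Our main result, Theorem \ref{main}, says that \emph{a separable, simple, non-elementary $C^*$--algebra with a dense $^*$--subalgebra of finite GK dimension is $\Z$--stable}. Thus, if a simple unital infinite dimensional $C^*$--algebra satisfies the UCT, and the words of length at most $n$ in some finite selfadjoint generating set span a space of polynomially bounded dimension, then the algebra is classified by $K$--theory and traces. Two of the three steps do not need simplicity. Finite GK dimension $d$ implies $m$--comparison, with $m$ depending only on $d$ (Theorem \ref{comparison}), and it implies pureness as soon as there are no elementary subquotients (Theorem \ref{pure}). All three results hold for subquotients as well, and so they apply to the subquotients of $C(G)$ whenever $G$ has finite topological dimension.

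Growth of filtrations of $C^*$--algebras goes back to Voiculescu \cite{Voiculescu}, and Kirchberg and Vaillant proved that subexponential growth implies nuclearity \cite{KV}. To our knowledge, regularity beyond nuclearity has so far been deduced from growth only in the presence of an underlying group or groupoid. Finite nuclear dimension for finitely generated groups of polynomial growth \cite{EM, EGM} rests on Gromov's theorem and on the structure of nilpotent groups. Growth of orbits yields comparison for actions and groupoids \cite{DZ, Naryshkin, LMW}, and it has recently been related to dynamic asymptotic dimension \cite{AB}. These dynamical results concern a different notion of growth, and their proofs move points of a space. In our setting there is no distinguished commutative subalgebra, and there are no points to move.

Our substitute is probabilistic. On a subspace of dimension $N$, an estimate for the expectation of a random element becomes an estimate for its norm, at the cost of a factor $N$. This plays the role that rapid decay plays in the proof of strict comparison for reduced group $C^*$--algebras \cite{AGKP}. It is then enough to build random approximate isometries whose expected defect decays faster than a large power of their degree. We obtain them by repeatedly sending the defect to a random place and evicting whatever is found there. The idea comes from the resampling algorithm of Moser and Tardos \cite{MT}, although the analysis has to be carried out with operator inequalities. Divisibility follows from a non-commutative version of the general position arguments of dimension theory.

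The last step leads from pureness to $\Z$--stability for simple nuclear algebras, and does not involve growth. It was proved by Winter under locally finite nuclear dimension \cite{Winter} and by Matui and Sato for finitely many extreme traces \cite{MS}. In general it reduces to uniform property $\Gamma$ \cite{CETW}. We verify the latter by means of the projections in the tracial ultrapower provided by Fu and Lin \cite{FL, Lin}; compare \cite{Vaccaro}. This implication belongs to the much studied Toms-Winter conjecture. We include a complete proof, but claim no priority for it.

Sect.~\ref{prel} fixes notation and recalls the results that we use. Sect.~\ref{basic} contains the first consequences of finite dimension, including bounds on the real and stable ranks. Comparison, divisibility and $\Z$--stability are proved in Sects.~\ref{comp}, \ref{div} and \ref{zstab}. In Sect.~\ref{cqg} we return to quantum groups and comment on the limits of the results.

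\section{Preliminaries on the GK dimension and the Cuntz semigroup}\label{prel}

All $C^*$--algebras are separable, apart from von Neumann algebras and ultrapowers. A \emph{subquotient} is a closed ideal in a quotient. We write $|x|^2=x^*x$ and $\her(a)=\overline{aAa}$. For $\eta>0$ we fix a $C^\infty$--function $f_\eta:\mathbb R\to[0,1]$ which vanishes on $(-\infty,\eta/2]$ and equals $1$ on $[\eta,\infty)$.

\subsection{Growth}
For a finite dimensional subspace $V$ of a unital algebra $R$, let $V_n$ be the span of the products of at most $n$ elements of $V$. Then $\gkdim(R)\leq d$ means that $\dim V_n=O(n^{d'})$ for every $V$ and every $d'>d$. Our proofs need only the following local condition.

\begin{defn}
A unital $C^*$--algebra $A$ satisfies $\gdim(A)\leq d$ if every finite subset of $A$ can be approximated arbitrarily well by elements of a unital $^*$--subalgebra $R$ with $\gkdim(R)\leq d$. For non-unital $A$ we apply the definition to the unitisation.
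\end{defn}

This holds if $A$ has a dense $^*$--subalgebra of GK dimension at most $d$. It passes to quotients and to matrix algebras. By \cite{KV} it implies that $A$ is locally approximated by nuclear subalgebras, and hence is nuclear.

Given a selfadjoint finite dimensional subspace $V\subset A$, we call $x\in A$ \emph{smooth} if $\operatorname{dist}(x,V_n)=O(n^{-M})$ for every $M$. Smooth elements form a $^*$--algebra. By Jackson's approximation theorem, it contains $f(h)$ whenever $h=h^*\in V$ and $f\in C^\infty(\mathbb R)$.

\subsection{Comparison and divisibility}
For $a,b\in(A\otimes\K)_+$ one writes $a\precsim b$ if $a=\lim x_n^*bx_n$ for some sequence $(x_n)$. The associated classes $[a]$ form the Cuntz semigroup $\Cu(A)$, and $x\ll[a]$ means that $x\leq[(a-\eps)_+]$ for some $\eps>0$. If $I$ is an ideal of $A$, then $\Cu(I)$ is a hereditary ordered subsemigroup of $\Cu(A)$. Unless otherwise stated, a \emph{trace} is a lower semicontinuous trace with values in $[0,\infty]$. Its rank function is $d_\tau(a)=\sup_\eta\tau(f_\eta(a))$. We use the following standard facts.
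\begin{itemize}
\item[(C1)] If $a,b\geq0$ and $\|a-b\|<\eps$, then $(a-t-\eps)_+\precsim(b-t)_+$ for $t\geq0$.
\item[(C2)] If $a\precsim b$ and $\eta>0$, there are $\delta>0$ and $X$ such that $X^*X=f_\eta(a)$ and $XX^*\in\her((b-\delta)_+)$.
\item[(C3)] If $h=h^*$, $z\geq0$ and $h\leq z$, then $\tau(h_+)\leq\tau(z)$ for every trace.
\item[(C4)] If $A$ is nuclear, $2d_\tau(x)\leq d_\tau(y)$ for every trace, and $x'\ll x$, then $rx'\leq ry$ for some $r\geq1$.
\end{itemize}
The last one combines \cite[Sect.~2.2]{Robert} with the fact that the functionals on the Cuntz semigroup of an exact algebra are given by traces, see \cite{ERS}.

The algebra $A$ has \emph{$m$--comparison} if $x\leq y_0+\dots+y_m$ whenever $(r_j+1)x\leq r_jy_j$ for some $r_0,\dots,r_m\geq1$. It is \emph{$m$--almost divisible} if for all $x'\ll x$ and $N\geq1$ there is $y$ with $Ny\leq x$ and $x'\leq(N+1)(m+1)y$. It is \emph{pure} if both conditions hold with $m=0$. We need the following theorem of Antoine, Perera, Thiel and Vilalta.

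\begin{thm}[\cite{APTV}]\label{aptv}
A $C^*$--algebra which has $m$--comparison and is $m'$--almost divisible, for some $m$ and $m'$, is pure.
\end{thm}

A $C^*$--algebra has no nonzero elementary subquotient if and only if none of its hereditary subalgebras has a finite dimensional irreducible representation \cite{TV}.

Order zero maps are always completely positive and contractive. Such a map has the form $\theta(x)=\theta(1)\pi(x)$, where $\pi$ is a $^*$--homomorphism into the bidual commuting with $\theta(1)$. Every $^*$--homomorphism from a finite dimensional $C^*$--algebra to $A^{**}$ is a pointwise strong$^*$ limit of order zero maps into $A$ \cite[Lemma 1.1]{HKW}.

\section{Basic properties}\label{basic}

The simplest link between growth and topological dimension is elementary.

\begin{prop}\label{ranks}
If $\gdim(A)\leq d$, then $A$ has real rank at most $d$ and stable rank at most $d+1$.
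\end{prop}

\begin{proof}
We may assume $A$ unital. Let $k=\lfloor d\rfloor$, and let $a_0,\dots,a_k$ lie in a subalgebra of GK dimension at most $d$. Consider the set $S$ of $\lambda\in\mathbb C^{k+1}$ for which $\sum|a_i-\lambda_i|^2$ is not invertible. For $\lambda\in S$ the $a_i$ have a common eigenvector with eigenvalues $\lambda_i$ in some representation, so $a_i\mapsto\lambda_i$ is a character of the algebra that they generate. If $S$ were Zariski dense, this algebra would map onto the polynomial algebra in $k+1>d$ variables. Hence there are arbitrarily small real vectors $\lambda\notin S$. Taking the $a_i$ selfadjoint gives the first claim, and taking them arbitrary gives the second.
\end{proof}

All our random variables take finitely many values. For a random element $Y$ of a $C^*$--algebra we set
$$\|Y\|_\E=\|\E\,Y^*Y\|^{1/2}.$$
This is a Hilbert module norm, so it satisfies the triangle inequality and $\|\E Y\|\leq\|Y\|_\E$. From now on, growth will be used only through the following estimate.

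\begin{lemma}\label{transfer}
If $Y$ takes values in a subspace of dimension $N$, then $(\E\|Y\|^2)^{1/2}\leq N\|Y\|_\E$.
\end{lemma}

\begin{proof}
An Auerbach basis gives functionals $\omega_1,\dots,\omega_N$ of norm one such that $\|y\|\leq\sum|\omega_i(y)|$ on the subspace. By the Hahn-Banach theorem and polar decomposition, there are states $\varphi_i$ with $|\omega_i(y)|^2\leq\varphi_i(y^*y)$. Therefore $\E\|Y\|^2\leq N\sum_i\varphi_i(\E\,Y^*Y)$.
\end{proof}

In a space of dimension $d$, at most $d$ hypersurfaces in general position pass through any point. The next lemma is an analogue for the level sets of elements that need not commute. Notice that the bound does not depend on their number.

\begin{lemma}\label{position}
Let $A$ be unital with $\gdim(A)\leq d$, and set $m=\lfloor4d\rfloor+2$. For $l=1,\dots,q$, let $w_l\in M_r(A)$ be a positive contraction and let
$$\Psi_l:M_r(A)\to A,\qquad\Psi_l(z)=\sum_\alpha x_{l,\alpha}zx_{l,\alpha}^*,$$
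be a contractive map given by finitely many rows $x_{l,\alpha}\in M_{1,r}(A)$. Let $\eta>0$ and let $J\subset[0,1]$ be a nonempty open interval. Then there are positive contractions $w_l'$ with $\|w_l'-w_l\|<\eta$, points $t_l\in J$ and continuous functions $\beta_l:[0,1]\to[0,1]$ with $\beta_l(t_l)=1$, such that
$$\Big\|\sum_{l=1}^q\Psi_l(\beta_l(w_l'))\Big\|\leq m.$$
\end{lemma}

\begin{proof}
Approximate the $w_l$ by positive contractions $w_l'$, and the $\Psi_l$ by contractive maps $\Psi_l'$ of the same form, so that all entries lie in a $^*$--subalgebra of GK dimension at most $d$ and $\sum\|\Psi_l-\Psi_l'\|\leq1/2$. Let $V$ be spanned by these entries and their adjoints.

For a large integer $M$, choose $t_1,\dots,t_q$ independently and uniformly among the $M$ points that divide $J$ into $M+1$ equal parts. Put
$$\beta_l(t)=(1-(t-t_l)^2)^{M^2},\qquad B_l=\Psi_l'(\beta_l(w_l')).$$
Since $\beta_l(t)\leq\exp(-M^2(t-t_l)^2)$, we have $\E\beta_l\leq C/M$, with $C$ depending only on $J$. Thus the $B_l$ are independent positive contractions with $\E B_l^2\leq C/M$.

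Let $W$ be a word in the $B_l$. We always have $|B_lW|^2\leq|W|^2$, and $\E|B_lW|^2\leq(C/M)\,\E|W|^2$ if $B_l$ does not occur in $W$. Set $p=m-1>4d$. It follows that $\|W\|_\E=O(M^{-p/2})$ if $W$ contains at least $p$ distinct letters. A word of fixed length takes values in $V_n$ with $n=O(M^2)$. By Lemma \ref{transfer}, $\E\|W\|\to0$ as $M\to\infty$ for every such word.

Fix $L$ with $q^pp^L+1\leq(p+1/2)^L$. At most $q^pp^L$ words of length $L$ have fewer than $p$ distinct letters. Expanding the $L$--th power, we get $\E\|\sum B_l\|^L\leq q^pp^L+1$ for large $M$. So $\|\sum B_l\|\leq p+1/2$ for some choice of the $t_l$, and the statement follows.
\end{proof}

\section{Polynomial growth and comparison}\label{comp}

\begin{thm}\label{comparison}
For every $d$ there is an integer $K$ with the following property. If $\gdim(A)\leq d$ and $x,y\in\Cu(A)$ satisfy $Krx\leq ry$ for some $r\geq1$, then $x\leq y$.
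\end{thm}

The hypothesis provides a random contraction which is nearly isometric on average, and whose range is thinly spread. We shall improve it by an iteration. Each step multiplies the degree by at most $8k^3$, while the expected defect decays at a rate which is exponentially small in $k$. For large $k$ this beats the loss in Lemma \ref{transfer}. The next three lemmas hold in any unital $C^*$--algebra $A$.

\begin{lemma}\label{start}
For every $\kappa>0$ there is an integer $K$ as follows. If finitely many $y_\alpha\in A$ satisfy $f:=\sum y_\alpha^*y_\alpha\leq1$ and $\sum y_\alpha y_\alpha^*\leq1/K$, then there is a random contraction $g\in\sum y_\alpha A$ with
$$\E\,gg^*\leq\kappa/2,\qquad\E\,g^*g\geq f-\kappa/2.$$
\end{lemma}

\begin{proof}
Let $Y=\sum\zeta_\alpha y_\alpha$, where the $\zeta_\alpha$ are independent uniform cube roots of unity, and let $H=Y^*Y$. Then $\E\,YY^*\leq1/K$ and
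$$\E(H-f)^2=\sum_{\alpha\neq\beta}y_\alpha^*y_\beta y_\beta^*y_\alpha\leq1/K.$$
Since $f$ is not random, the formula
$$e^{itH}-e^{itf}=i\int_0^te^{isH}(H-f)e^{i(t-s)f}\,ds$$
gives $\|e^{itH}-e^{itf}\|_\E\leq|t|K^{-1/2}$. Fix $\varphi\in C_c^\infty(\mathbb R)$ with $\varphi(t)=t$ on $[0,1]$ and $0\leq\varphi(t)\leq\min(t,1+\kappa/4)$ for $t\geq0$. By Fourier inversion, $\|\varphi(H)-f\|_\E\leq C_\varphi K^{-1/2}$. Write $\varphi(t)=t\psi(t)^2$ on $[0,\infty)$, with $\psi$ continuous and $0\leq\psi\leq1$. Then $g=(1+\kappa/4)^{-1/2}Y\psi(H)$ is a contraction, $gg^*\leq YY^*$, and $\E\,g^*g\geq f-\kappa/4-C_\varphi K^{-1/2}$. It remains to take $K$ large.
\end{proof}

We now describe one step of the iteration. Fix $k\geq2$. Let $P$ be the Taylor polynomial of degree $k^2$ of $(1-s)^{-1/2}$ at $0$, and define polynomials on $[0,1]$ by
$$s=t-t^{2k},\qquad u=P(s),\qquad v=t^ku,\qquad h=1-(1-t)^k.$$
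We have $0\leq s\leq1-1/(2k)$. This is clear for $t\leq1-1/(2k)$, and for larger $t$ it follows from $t^{2k-1}\geq1/(2k)$. Moreover
$$1+s+\dots+s^{k^2}\leq P(s)^2\leq(1-s)^{-1}\leq2k.$$
Therefore $\ell:=1-(1-t)u^2-v^2=1-(1-s)P(s)^2$ satisfies $0\leq\ell\leq s^{k^2+1}\leq e^{-k/2}t$. Also $v^2(1-h^2)\leq4kt^{2k}(1-t)^k\leq4k4^{-k}t$. With $\theta_k=e^{-k/2}+8k4^{-k}$, we obtain
\begin{equation}\label{poly}
\begin{gathered}
\ell+2v^2(1-h^2)\leq\theta_kt,\qquad u\geq1,\qquad0\leq h\leq1,\\
(u-1)^2\leq2kt,\qquad v^2\leq2kt,\qquad h^2\leq kt.
\end{gathered}
\end{equation}
For contractions $x,g\in M_{2,1}(A)$, put $D=1-x^*x$, $w=gh(D)$ and
$$T(x,g)=(1-ww^*)\,x\,u(D)+w\,v(D).$$
The factor $u(D)$ repairs $x$ where the defect $D$ is small. The second term sends the remaining defect along $g$, and the factor $1-ww^*$ makes room for it. Notice that $T$ is a $^*$--polynomial in $x$ and $g$ of degree at most $8k^3$.

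\begin{lemma}\label{step}
The element $x'=T(x,g)$ is a contraction. With $u$, $v$, $h$ evaluated at $D$,
\begin{align*}
1-x'^*x'&\leq\theta_kD+8k\,x^*gDg^*x+8|g^*x(u-1)|^2+2vh(1-g^*g)hv,\\
|x'-x|^2&\leq12kD+3k\,x^*gDg^*x.
\end{align*}
\end{lemma}

\begin{proof}
We have $x'=RC$, where $R=(1-ww^*,\ w)$ and $C=\binom{xu}{v}$. Here $RR^*=1-ww^*+(ww^*)^2\leq1$ and $C^*C=1-\ell(D)\leq1$, so $x'$ is a contraction. A positive $2\times2$ block matrix is dominated by twice its diagonal. Applying this to $1-R^*R$, we find
\begin{align*}
1-x'^*x'&=\ell(D)+C^*(1-R^*R)C\\
&\leq\ell(D)+4|w^*xu|^2+2v^2(1-h^2)+2vh(1-g^*g)hv.
\end{align*}
Now $|w^*xu|^2\leq2|w^*x|^2+2|g^*x(u-1)|^2$ and $|w^*x|^2\leq k\,x^*gDg^*x$. This gives the first inequality. The second follows from \eqref{poly} and
\[x'-x=(1-ww^*)x(u-1)-ww^*x+wv.\qedhere\]
\end{proof}

The troublesome term is $x^*gDg^*x$, the defect created by eviction. It need not be small compared with $D$, and along the iteration $x$ and $D$ are correlated. We deal with this by splitting $x$ according to the time at which its parts were created.

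\begin{lemma}\label{decay}
Let $\rho\geq1$ satisfy $\rho^2\theta_k\leq1/32$. There is $\kappa>0$, depending only on $k$ and $\rho$, with the following property. Let $g\in M_{2,1}(A)$ be a random contraction, and let $\mathcal X$ be a set of contractions stable under $T(\cdot,g)$ for all values of $g$. Assume that
\begin{itemize}
\item[{\rm a)}] $\E\,gg^*\leq\kappa$,
\item[{\rm b)}] $z^*\,\E(1-g^*g)\,z\leq\kappa z^*z$ for all $x\in\mathcal X$ and $z\in\her(1-x^*x)$.
\end{itemize}
Let $x_0\in\mathcal X$ and $x_n=T(x_{n-1},g_n)$, where the $g_n$ are independent copies of $g$. Then $D_n=1-x_n^*x_n$ satisfies $\|\E D_n\|\leq4\rho^{-2n}$.
\end{lemma}

\begin{proof}
The positive map $\Phi(z)=\E\,gzg^*$ has norm at most $\kappa$. Put $\Delta_0=x_0$ and $\Delta_n=x_n-x_{n-1}$. Taking suprema over all starting points in $\mathcal X$, define
$$\alpha_n=\sup\|\E D_n\|^{1/2},\qquad\beta_n=\sup\|\Phi(D_n)^{1/2}x_n\|_\E,\qquad\gamma_n=\sup\|\Delta_n\|_\E.$$
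Then $\alpha_0,\gamma_0\leq1$. Average the inequalities of Lemma \ref{step} over $g_{n+1}$. By a), b) and \eqref{poly}, the last two terms of the first inequality contribute at most $16k\kappa D_n$ and $4k\kappa D_n$. Averaging also over $g_1,\dots,g_n$, we get
\begin{equation}\label{rec1}
\alpha_{n+1}^2\leq(\theta_k+20k\kappa)\alpha_n^2+8k\beta_n^2,\qquad\gamma_{n+1}^2\leq12k\alpha_n^2+3k\beta_n^2.
\end{equation}

Let $j\leq n$. Conditionally on $g_1,\dots,g_j$, the element $\Delta_j$ is fixed, and $x_n$ is obtained in $n-j$ steps from $x_j\in\mathcal X$. So the conditional expectation of $\Phi(D_n)$ is at most $\kappa\alpha_{n-j}^2$, whence
$$\E\,\Delta_j^*\Phi(D_n)\Delta_j\leq\kappa\alpha_{n-j}^2\,\E|\Delta_j|^2.$$
Since $x_n=\Delta_0+\dots+\Delta_n$, the triangle inequality gives
\begin{equation}\label{rec2}
\beta_n\leq\sqrt\kappa\,\sum_{j=0}^n\alpha_{n-j}\gamma_j.
\end{equation}

Set $\sigma=(2\rho\sqrt{8k})^{-1}\leq1$, and choose $\kappa$ so that
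$$20k\kappa\rho^2\leq1/32,\qquad2\sqrt\kappa\,(1+3\rho\sqrt{12k})\leq\sigma.$$
Let $S_N=\sum_{n=0}^N\rho^n\alpha_n$ and $S_N'=\sum_{n=0}^N\rho^n\beta_n$, with $S_{-1}=S_{-1}'=0$. By \eqref{rec1} and \eqref{rec2},
\begin{align*}
S_N&\leq1+\tfrac14S_{N-1}+\rho\sqrt{8k}\,S_{N-1}',\\
S_N'&\leq\sqrt\kappa\,S_N\big(1+\rho\sqrt{12k}\,(S_{N-1}+S_{N-1}')\big).
\end{align*}
By induction, $S_N\leq2$ and $S_N'\leq\sigma$ for all $N$. In particular $\alpha_n\leq2\rho^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Set $L=8k^3$ and $\rho=(2L)^{d+1}$, with $k$ so large that $\rho^2\theta_k\leq1/32$. Take $\kappa$ from Lemma \ref{decay}, and then $K$ from Lemma \ref{start}. These constants depend only on $d$.

We may assume $A$ unital. If $x'\ll x$, then $Krx'\leq ry'$ for some $y'\ll y$. So it suffices to treat classes represented in a matrix algebra over $A$, and we may assume that $x=[a]$ and $y=[b]$ with $a,b\in A_+$. Given $\eps>0$, we have to show that $(a-\eps)_+\precsim b$.

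By (C2) there are $\delta>0$ and a contraction $X\in M_{r,Kr}(A)$, with entries in $\overline{(b-\delta)_+A}$, such that $X^*X=f_{\eps/4}(a)\otimes1_{Kr}$. The elements $(Kr)^{-1/2}X_{ij}$ satisfy the hypothesis of Lemma \ref{start} with $f=f_{\eps/4}(a)$. Let $g^\circ$ be the resulting random contraction, and notice that $f_\delta(b)g^\circ=g^\circ$.

Approximate $a$, $b$ by positive elements $a'$, $b'$, and the values of $g^\circ$ by contractions $g'$, all in a finite dimensional selfadjoint subspace $V$ of a $^*$--subalgebra of GK dimension at most $d$. Put
$$b_1=f_\delta(b'),\qquad c=f_{\eps/2}(a'),\qquad g=\binom{b_1g'}{0},\qquad x_0=\binom{0}{1-c}.$$
If the approximation is good enough, then $\|a-a'\|<\eps/2$, $\|b-b'\|<\delta/2$, and
$$\E\,gg^*\leq\kappa,\qquad\E\,g^*g\geq f_{\eps/4}(a')-\kappa.$$
Let $\mathcal X$ be the set of contractions of the form
\begin{equation}\label{form}
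\binom{z}{(1-c)G},\qquad z\in\overline{b_1Ac},\quad G\in1+\her(c)\text{ invertible}.
\end{equation}
It contains $x_0$. The defect $D$ of any element of $\mathcal X$ lies in $\her(c)$, on which $f_{\eps/4}(a')$ acts as a unit. The map $T(\cdot,g)$ keeps the first entry in $\overline{b_1Ac}$, and replaces $G$ by the invertible element $Gu(D)$. Thus Lemma \ref{decay} applies. As $D_n^2\leq D_n$, it yields $\|D_n\|_\E\leq2\rho^{-n}$.

The entries of $x_0$ and of the values of $g$ are smooth. Hence $x_0$ and $g$ can be approximated by contractions with entries in $V_{2^n}$, with an error which is $O(2^{-nM})$ for every $M$. Run $n$ steps of the iteration with these approximants, and let $\widetilde D_n$ be the resulting defect. It takes values in $V_{2(2L)^n}$. The map $T$ is Lipschitz on pairs of contractions, with a constant depending only on $k$, so $\|\widetilde D_n-D_n\|\leq\rho^{-n}$ for large $n$. By Lemma \ref{transfer},
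$$(\E\|\widetilde D_n\|^2)^{1/2}\leq3\,(2L)^{-n(d+1)}\dim V_{2(2L)^n}\longrightarrow0.$$
Therefore $\|D_n\|<1$ for some $n$ and some outcome.

Write the corresponding $x_n$ as in \eqref{form}, and put $z_1=zG^{-1}$. Since $x_n^*x_n$ is invertible, $z_1^*z_1+(1-c)^2\geq\eta$ for some $\eta>0$. The element $a_1=(a'-\eps/2)_+$ satisfies $ca_1=a_1$, so $\eta a_1^2\leq a_1z_1^*z_1a_1$. By (C1),
\[(a-\eps)_+\precsim a_1\precsim z_1z_1^*\precsim b_1\precsim b.\qedhere\]
\end{proof}

\begin{cor}\label{bytraces}
If $\gdim(A)\leq d$, then every subquotient of $A$ has $(K-1)$--comparison. Moreover, if $x,y\in\Cu(A)$ satisfy $2Kd_\tau(x)\leq d_\tau(y)$ for every trace $\tau$, then $x\leq y$.
\end{cor}

\begin{proof}
If $(r_j+1)x\leq r_jy_j$ for $j=0,\dots,K-1$, then $Krx\leq r\sum y_j$ with $r=\prod r_j$. This proves the first claim for quotients of $A$, and hence for their ideals. For the second, let $x'\ll x$. By (C4), $Krx'\leq ry$ for some $r$, so $x'\leq y$.
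\end{proof}

\section{Polynomial growth and divisibility}\label{div}

\begin{thm}\label{pure}
Let $\gdim(A)<\infty$, and let $B$ be a subquotient of $A$. If $B$ has no nonzero elementary subquotient, then $B$ is pure.
\end{thm}

We have to divide a given rank function by $n$, up to a factor independent of $n$. This can be done on average by finitely many order zero maps from $M_n$, but there is no control on their number. We use general position to merge them into a bounded number of pieces. As in Lemma \ref{position}, let $m=\lfloor4d\rfloor+2$.

\begin{lemma}\label{merge}
Let $A$ be unital with $\gdim(A)\leq d$, let $a\in A_+$, and let $\theta_1,\dots,\theta_N:M_n\to\her(a)$ be order zero maps. There is $s\in\Cu(A)$ such that, for every trace $\tau$ and every $j$,
$$n\,d_\tau(s)\leq16m\,d_\tau(a),\qquad m\,\tau\big((\theta_j(e_{11})-\tfrac12)_+\big)\leq d_\tau(s).$$
\end{lemma}

\begin{proof}
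By a \emph{system} we mean a finite family of rows $x_\alpha\in M_{1,r}(A)$, with entries in $\overline{aA}$, such that
$$\sum x_\alpha x_\alpha^*\leq1,\qquad w:=\frac1n\sum x_\alpha^*x_\alpha\leq1.$$
We call $w$ its weight. Since $\sum x_\alpha x_\alpha^*$ is a contraction in $\her(a)$, we have $n\tau(w)\leq d_\tau(a)$.

Fix $1/4=r_0>r_1>\dots>r_N=1/8$. We start from $2m$ zero systems and modify them in $N$ steps. Denote by $s_j$ the sum of the classes $[(w-r_j)_+]$, over the weights $w$ of the $2m$ systems present after step $j$. We shall arrange that
\begin{equation}\label{goal}
s_{j-1}\leq s_j,\qquad m\,\tau\big((\theta_j(e_{11})-\tfrac12)_+\big)\leq d_\tau(s_j).
\end{equation}
As $d_\tau((w-1/8)_+)\leq8\tau(w)$, the element $s=s_N$ will then prove the lemma.

Consider step $j$. Let $(x_{l,\alpha})_\alpha$, $l=1,\dots,2m$, be the current systems, with weights $w_l$ and associated maps $\Psi_l$. Apply Lemma \ref{position}, with $J$ the middle third of $(r_j,r_{j-1})$ and $\eta$ its length, to get $w_l'$, $t_l$ and $\beta_l$. The function $\phi_l=(1-\beta_l)1_{(t_l,1]}$ is continuous, and $\beta_l+\phi_l$ is at most $1$, with equality on $[t_l,1]$. Put
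$$c_l=(\beta_l+\phi_l)(w_l')^{1/2},\qquad P_l=\Psi_l(c_l^2).$$
Write $\theta_j=\theta_j(1)\pi(\cdot)$, and define
$$y_i=\theta_j(1)^{1/2}\pi(e_{i1})\in\her(a),\qquad\Theta(z)=\frac1n\sum_{i=1}^ny_i^*zy_i.$$
Then $\sum y_iy_i^*=\theta_j(1)\leq1$, $\Theta(1)=\theta_j(e_{11})$, and $\tau(\Theta(z))\leq\tau(z)/n$ for $z\geq0$. The new $l$--th system consists of the rows
$$(x_{l,\alpha}c_l,\ 0)\quad\text{and}\quad(0,\ (1-P_l)^{1/2}y_i),$$
for all $\alpha$ and $i$. It is a system, with weight $c_lw_lc_l\oplus v_l$, where $v_l=\Theta(1-P_l)$. By (C1),
$$(w_l-r_{j-1})_+\precsim(w_l'-t_l)_+=(c_lw_l'c_l-t_l)_+\precsim(c_lw_lc_l-r_j)_+.$$
Hence $s_{j-1}\leq s_j$, and also
\begin{equation}\label{solid}
\sum_l\Big([(w_l'-t_l)_+]+[(v_l-\tfrac14)_+]\Big)\leq s_j.
\end{equation}

By Lemma \ref{position}, $\sum_l(1-P_l)\geq m-\sum_l\Psi_l(\phi_l(w_l'))$. Apply $\Theta$ and use $v_l\leq\frac14+(v_l-\frac14)_+$. This gives
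$$m\big(\theta_j(e_{11})-\tfrac12\big)\leq\sum_l(v_l-\tfrac14)_++\sum_l\Theta\Psi_l(\phi_l(w_l')).$$
Finally,
$$\tau\big(\Theta\Psi_l(\phi_l(w_l'))\big)\leq\tau\big(\phi_l(w_l')^{1/2}\,w_l\,\phi_l(w_l')^{1/2}\big)\leq d_\tau((w_l'-t_l)_+).$$
Together with (C3) and \eqref{solid}, this proves \eqref{goal}.
\end{proof}

\begin{lemma}\label{divide}
Let $A$ and $a$ be as above, and assume that $\her(a)$ has no finite dimensional irreducible representation. For all $n\geq1$ and $\eps>0$ there is $s\in\Cu(A)$ such that, for every trace,
$$\tfrac m4\,d_\tau((a-\eps)_+)\leq n\,d_\tau(s)\leq16m\,d_\tau(a).$$
\end{lemma}

\begin{proof}
The von Neumann algebra $\her(a)^{**}$ has no finite type I summand, so it contains $M_n$ unitally. Thus there is a net of order zero maps $\theta:M_n\to\her(a)$ with $\theta(1)\to1$ strongly. For $b=f_\eps(a)$, the elements $2b^{1/2}(\theta(1)-\frac12)_+b^{1/2}$ converge weakly to $b$. By the Hahn-Banach theorem there is a convex combination with
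$$b-\tfrac12\leq\sum_j2\lambda_j\,b^{1/2}(\theta_j(1)-\tfrac12)_+b^{1/2}.$$
Take $s$ from Lemma \ref{merge} for these $\theta_j$. By (C3),
\[\tfrac12d_\tau((a-\eps)_+)\leq\tau((b-\tfrac12)_+)\leq2n\max_j\tau\big((\theta_j(e_{11})-\tfrac12)_+\big)\leq\tfrac{2n}m\,d_\tau(s).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
We may assume that $A$ is unital and that $B$ is an ideal. Let $x'\ll x$ in $\Cu(B)$ and let $N\geq1$. After passing to a matrix algebra, there are $a\in B_+$ and $\eps>0$ with $x'\leq[(a-\eps)_+]$ and $[a]\leq x$. Lemma \ref{divide}, with $n=32KmN$, gives $s$ such that
$$2K\,d_\tau(Ns)\leq d_\tau(a),\qquad d_\tau((a-\eps)_+)\leq128KN\,d_\tau(s)$$
for all traces on $A$. By Cor.~\ref{bytraces}, $Ns\leq x$ and $x'\leq256K^2Ns$. In particular $s\in\Cu(B)$. So $B$ is $256K^2$--almost divisible and has $(K-1)$--comparison, and Theorem \ref{aptv} applies.
\end{proof}

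\section{Polynomial growth and $\Z$--stability}\label{zstab}

Recall that $B$ is called $\Z$--stable if $B\cong B\otimes\Z$.

\begin{thm}\label{main}
Let $A$ be a separable $C^*$--algebra with $\gdim(A)<\infty$, for instance one with a dense $^*$--subalgebra of finite GK dimension. Then every simple non-elementary subquotient of $A$ is $\Z$--stable.
\end{thm}

Such a subquotient $B$ is nuclear, and it is pure by Theorem \ref{pure}. Nothing else about $B$ will be used. If $B$ has no nonzero densely finite trace, then by comparison it is purely infinite, hence $\mathcal O_\infty$--stable \cite{KP} and $\Z$--stable. We assume from now on that such a trace exists.

\subsection{Projections in the tracial ultrapower}
We begin with a standard normalisation, cf.\ \cite[Sect.~6]{ERS}. Let $e$ be a nonzero positive contraction in the Pedersen ideal, so that $d_\tau(e)\leq C\tau(e)$ for some $C$ and all traces. The sum $N^{-1}\sum_{i\geq1}d_\tau((e-i/N)_+)$ differs from $\tau(e)$ by at most $C\tau(e)/N$. By almost divisibility, for all $0<\lambda<\mu$ there is therefore $x\in\Cu(B)$ with $\lambda\tau(e)\leq d_\tau(x)\leq\mu\tau(e)$. Take $\lambda_1<\mu_1<\lambda_2<\cdots$ converging to $1$. The corresponding classes increase, by strict comparison, and their supremum $[b]$ satisfies $d_\tau(b)=\tau(e)$. Since $\Z$--stability is invariant under stable isomorphism \cite{TW}, we may replace $B$ by $\her(b)\subset B\otimes\K$. Then all densely finite traces on $B$ are bounded, and the space $T(B)$ of tracial states is compact.

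Write $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$ and $\|x\|_2=\sup_{\tau\in T(B)}\|x\|_{2,\tau}$. Fix a free ultrafilter $\omega$, and let $M$ be the quotient of $\ell^\infty(B)$ by the sequences with $\lim_\omega\|x_i\|_2=0$. By Dini's theorem $M$ is unital. It has a faithful family of \emph{limit traces} $(x_i)\mapsto\lim_\omega\tau_i(x_i)$, with $\tau_i\in T(B)$.

By a theorem of Lin \cite{Lin}, a simple, stably finite, pure $C^*$--algebra has tracial approximate oscillation zero. By Fu and Lin \cite[Sect.~6]{FL}, the latter property implies that \emph{$M$ has real rank zero}.

\begin{lemma}\label{partition}
Let $F\subset M$ be a unital finite dimensional $C^*$--subalgebra, $W\subset M$ a finite set, $n\geq2$ and $\eta>0$. There are orthogonal projections $q_1,\dots,q_n\in F'\cap M$ such that $|\tau(q_lw)-\tau(w)/n|\leq\eta$ for all $l$, all $w\in W$ and all limit traces $\tau$.
\end{lemma}

\begin{proof}
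We first show that every projection $p\in M$ is a sum of $n$ projections with equal limit traces. Lift $p$ to positive contractions $b_i$. By almost divisibility there are $y_i'\ll y_i$ with $ni\,y_i\leq[(b_i-\frac14)_+]$ and $[(b_i-\frac12)_+]\leq(ni+1)y_i'$. By (C2), $\her((b_i-\frac14)_+)$ contains $n$ orthogonal positive contractions, each of trace at least $i\,d_\tau(y_i')$ for every $\tau$. They define orthogonal positive contractions in $pMp$ of limit traces at least $\tau(p)/n$. Their sum must be $p$, so they are the required projections.

The algebra $F'\cap M$ is a direct sum of corners of $M$. Hence it has real rank zero, and its projections can be split in the same way. Averaging over the unitary group of $F$ and taking real and imaginary parts, we may assume that $W$ consists of selfadjoint elements of $F'\cap M$. Approximate the first element of $W$ by one of finite spectrum. Compress the second by each of the resulting spectral projections, approximate again, and so on. We obtain projections $p_\alpha\in F'\cap M$ with sum $1$, and scalars $c_{\alpha,w}$, such that $\|p_\alpha wp_\alpha-c_{\alpha,w}p_\alpha\|\leq\eta$ for all $w\in W$. Split each $p_\alpha$ into $n$ projections $p_{\alpha,l}$ of equal traces, and put $q_l=\sum_\alpha p_{\alpha,l}$. Both $\tau(q_lw)$ and $\tau(w)/n$ are within $\eta/n$ of $n^{-1}\sum_\alpha c_{\alpha,w}\tau(p_\alpha)$.
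\end{proof}

\begin{lemma}\label{average}
Let $S\subset B$ be a finite set of selfadjoint contractions and let $\delta>0$. There are unital finite dimensional $C^*$--subalgebras $F_1,\dots,F_k$ of $M$ and, for each $a\in S$, selfadjoint elements $a_j\in F_j$, such that $k^{-1}\sum_j\tau((a-a_j)^2)\leq\delta$ for all limit traces.
\end{lemma}

\begin{proof}
Let $\sigma\in T(B)$. By Connes' theorem \cite{Connes}, $\pi_\sigma(B)''$ is hyperfinite. Hence there are a finite dimensional $C^*$--algebra $F$, selfadjoint contractions $a_F\in F$ and an order zero map $\theta:F\to B$ such that
$$R=1-\theta(1)+\sum_{a\in S}(a-\theta(a_F))^2$$
satisfies $\sigma(R)<\delta/6$. Since $T(B)$ is compact and convex, the Hahn-Banach theorem gives finitely many such elements $R_1,\dots,R_k$, repetitions allowed, with $k^{-1}\sum\tau(R_j)<\delta/6$ for all $\tau\in T(B)$.

We next replace each $\theta=\theta(1)\pi(\cdot)$ by a $^*$--homomorphism into $M$. For each summand of $F$, real rank zero gives a projection $q$ in the hereditary subalgebra of $M$ generated by $\theta(e_{11})$, with $\|(1-q)\theta(e_{11})\|^2\leq\delta/6$. Let $Q$ be the sum of the projections $\pi(e_{i1})q\pi(e_{1i})$ over all $i$ and all summands. Then $\theta'=\pi(\cdot)Q$ is a $^*$--homomorphism $F\to M$, and
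$$\theta(x)-\theta'(x)=\pi(x)\big((1-Q)\theta(1)-Q(1-\theta(1))\big).$$
It follows that $\|a-\theta'(a_F)\|_{2,\tau}^2\leq3\tau(R)+\delta/2$. The algebras $\theta'(F)+\mathbb C1$ and the elements $\theta'(a_F)$ are as required.
\end{proof}

\subsection{Central sequences}
We now add up small pieces taken from the commutants of the $F_j$. Each piece is chosen uncorrelated with the previous ones, for all traces at once.

\begin{lemma}\label{variable}
Let $S$ be a compact subset of the unitisation of $B$, and let $\eps>0$. There is $z=z^*\in B$ such that, for all $a\in S$ and $\tau\in T(B)$,
$$|\tau(za)|<\eps,\qquad|\tau(z^2a)-\tau(a)|<\eps,\qquad\|[z,a]\|_{2,\tau}<\eps,\qquad\tau(z^4)<5.$$
\end{lemma}

\begin{proof}
In view of the last inequality, by approximation and linearity we may assume that $S$ consists of $1$ and finitely many selfadjoint contractions of $B$. It is enough to find $z\in M$ satisfying the inequalities for all limit traces, with a uniform margin, and to take a suitable term of a selfadjoint lift.

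Take $F_j$ and $a_j$ from Lemma \ref{average}, with $\delta=\eps^2/8$. We choose $z_1,\dots,z_k$ in turn. Having defined $s=z_1+\dots+z_{j-1}$, put $z_j=q_1-q_2$, where the $q_l$ come from Lemma \ref{partition} for $F_j$ and $n=2k$. Then $z_j^3=z_j$, and for finitely many prescribed $w$ we have
$$\tau(z_jw)\approx0,\qquad\tau(z_j^2w)\approx\tau(w)/k.$$
Here $\approx$, and $\lessapprox$ below, allow an error which is as small as we please, uniformly in $\tau$. Notice that $\tau(sz_jsz_j)\leq\tau(z_j^2s^2)$. Moreover $z_j$ commutes with $a_j$, so $\|[z_j,a]\|_{2,\tau}^2\leq4\tau(z_j^2(a-a_j)^2)$. In the expansions of the following left hand sides, every term of odd degree in $z_j$ has the form $\tau(z_jw)$, with $w$ known in advance. We can thus arrange that
\begin{align*}
\tau((s+z_j)a)&\approx\tau(sa),\\
\tau((s+z_j)^2a)&\approx\tau(s^2a)+\tau(a)/k,\\
\|[s+z_j,a]\|_{2,\tau}^2&\lessapprox\|[s,a]\|_{2,\tau}^2+4\tau((a-a_j)^2)/k,\\
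\tau((s+z_j)^4)&\lessapprox\tau(s^4)+(6\tau(s^2)+1)/k.
\end{align*}
The second line, with $a=1$, gives $\tau(s^2)\approx(j-1)/k$. Summing over $j$, we see that $z=\sum z_j$ satisfies $\tau(za)\approx0$, $\tau(z^2a)\approx\tau(a)$, $\|[z,a]\|_{2,\tau}^2\lessapprox4\delta$ and $\tau(z^4)\lessapprox4$.
\end{proof}

\begin{lemma}\label{gamma}
The algebra $B$ has uniform property $\Gamma$. That is, for every $n$ there are projections $p_1,\dots,p_n\in M\cap B'$ with sum $1$, such that $\tau(p_la)=\tau(a)/n$ for all $a\in B$ and all limit traces.
\end{lemma}

\begin{proof}
We imitate the proof of the central limit theorem. Let $S\subset B$ be a finite set of contractions and let $N\geq1$. Choose $z_1,\dots,z_N$ successively by Lemma \ref{variable}, and put $Z_j=N^{-1/2}(z_1+\dots+z_j)$. When choosing $z_j$, use the tolerance $N^{-3}$ and the compact set consisting of $S$, $Z_{j-1}$ and the elements $e^{itZ_{j-1}}a$, for $a\in S$ and $t^2\leq N$.

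For selfadjoint $x$, $y$ one has $\|e^{i(x+y)}-e^{ix}e^{iy}\|_{2,\tau}\leq\frac12\|[x,y]\|_{2,\tau}$. Combining this with Taylor's formula and $\tau(|z_j|^3)\leq5$, we get, for fixed $t$,
$$\tau(e^{itZ_j}a)=\Big(1-\frac{t^2}{2N}\Big)\tau(e^{itZ_{j-1}}a)+O(N^{-3/2}),$$
uniformly in $j$, $a\in S$ and $\tau\in T(B)$. Let $N\to\infty$, while $S$ increases to a dense subset of the unit ball. The final sums form a sequence $Y_N$ of selfadjoint elements of $B$ such that, for all $a\in B$ and $t\in\mathbb R$,
$$\|[Y_N,a]\|_2\to0,\qquad\sup_{\tau\in T(B)}\big|\tau(e^{itY_N}a)-e^{-t^2/2}\tau(a)\big|\to0.$$

Let $f$ be a bounded Lipschitz function. Then $\|[f(Y_N),a]\|_2\to0$. L\'evy's continuity theorem, applied for $a\geq0$ along an arbitrary sequence of traces, shows that $\tau(f(Y_N)a)-\tau(a)\int f\,d\mu\to0$ uniformly in $\tau$, where $\mu$ is the standard Gaussian measure. Divide $\mathbb R$ into $n$ intervals of measure $1/n$, and approximate their indicator functions in $L^2(\mu)$ by Lipschitz partitions of unity. A diagonal argument yields the $p_l$.
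\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a separable nuclear algebra with compact nonempty $T(B)$ and no finite dimensional quotient, uniform property $\Gamma$ implies the uniform McDuff property \cite[Remark 4.3 and Theorem 4.6]{CETW}. This means that for every $n$ there are order zero maps $\varphi:M_n\to B$ which commute in norm with a given finite set as nearly as we wish, and for which $\sup_{\tau\in T(B)}\tau(1-\varphi(1))$ is as small as we wish.

Let $a,b\in B_+$ be nonzero and let $\eps>0$. For $\tau\in T(B)$,
$$d_\tau\big((b(1-\varphi(1))b-\eps)_+\big)\leq\eps^{-1}\|b\|^2\,\tau(1-\varphi(1)),$$
while $\inf_{\tau\in T(B)}d_\tau(a)>0$ by simplicity and compactness. By strict comparison we can therefore also require that $(b(1-\varphi(1))b-\eps)_+\precsim a$. The existence of such maps is the definition of tracial $\Z$--stability, which for separable simple nuclear algebras is equivalent to $\Z$--stability \cite{CLS}.
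\end{proof}

\begin{cor}\label{classification}
If $\gdim(A)<\infty$, then every simple subquotient of $A$ has nuclear dimension at most one. The simple, unital, infinite dimensional $C^*$--algebras with $\gdim(A)<\infty$ which satisfy the UCT are classified by the Elliott invariant.
\end{cor}

\begin{proof}
Elementary algebras have nuclear dimension zero, and simple nuclear $\Z$--stable algebras have nuclear dimension at most one \cite{CETWW, CE}. The second claim follows from the classification of unital simple nuclear $\Z$--stable algebras satisfying the UCT, see \cite{CGSTW}.
\end{proof}

\section{Remarks on compact quantum groups and the non-simple case}\label{cqg}

Let $G$ be a compact quantum group with $C(G)$ separable. Its topological dimension in the sense of \cite{DPR} is $\dim(G)=\gkdim(\Q_G)$, so $\gdim(C(G))\leq\dim(G)$. Our results specialise as follows.

\begin{cor}
Assume that $\dim(G)=d<\infty$. Then
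\begin{itemize}
\item[{\rm a)}] $C(G)$ has real rank at most $d$ and stable rank at most $d+1$,
\item[{\rm b)}] $C(G)$ has $m$--comparison, with $m$ depending only on $d$,
\item[{\rm c)}] every subquotient of $C(G)$ without nonzero elementary subquotients is pure,
\item[{\rm d)}] every simple subquotient of $C(G)$ is elementary or $\Z$--stable, and has nuclear dimension at most one.
\end{itemize}
The same holds for $C(G/H)$, for every closed quantum subgroup $H$.
\end{cor}

The last assertion holds because $C(G/H)$ has a dense $^*$--subalgebra contained in $\Q_G$. For a compact group, the real rank of $C(G)$ is the covering dimension of $G$, so the first bound in a) is attained, by \cite[Sect.~3]{DPR}.

\begin{ex}
In \cite{DPR} an algebra is said to have polynomial growth if each finitely generated subalgebra has finite GK dimension, with no uniform bound. This is enough for their $^*$--regularity theorem, but not for Theorem \ref{main}. The simple algebra of \cite{Toms}, which is not $\Z$--stable, is an inductive limit of matrix algebras over cubes, with connecting maps made of coordinate projections and point evaluations. The matrix valued polynomials form a dense $^*$--subalgebra which has polynomial growth in this weaker sense. By Theorem \ref{main}, every dense $^*$--subalgebra of this algebra has infinite GK dimension.
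\end{ex}

\begin{rem}
We have not shown that $\gdim(A)<\infty$ implies finite nuclear dimension when $A$ is not simple, nor that it implies the UCT. For the first question, Lemma \ref{decay} would have to be applied to approximately central elements. The difficulty is that the number of steps depends on the degree of these elements, while each step may multiply the commutators by a constant.
\end{rem}

\end{document}
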